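\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,parskip,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Linear spread of an infection in an exclusion process with two speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Susceptible and infected particles move on $\Z^d$ by symmetric exclusion, each type at its own rate, and the infection passes between neighbours at a finite rate. Linear growth with two different speeds is known when the particles walk independently. We prove it under exclusion, in every dimension $d\ge2$, for all positive rates and at every positive density. The proof compares both populations with independent walkers through product supermartingales, and follows the front with a marker whose scale adapts to its progress.
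\end{abstract}

\section{Introduction}

This paper concerns the reaction ${\bf S}+{\bf I}\to2{\bf I}$ in a lattice gas with hard-core exclusion. Each site of $\Z^d$ is vacant or holds one particle, which is either {\bf susceptible} or {\bf infected}. A susceptible particle jumps to each vacant neighbouring site at rate $D_S$, and an infected particle does so at rate $D_I$. A susceptible particle becomes infected at rate $\lambda$ times its number of infected neighbours. We write $S_t$ and $I_t$ for the sets of sites holding the two types at time $t$.

We start with $I_0=\{0\}$. Each site $x$ belongs to $S_0$ independently with probability $\rho_x$, where $\rho_0=0$. Our only assumption is that for some integer $M$,
\begin{equation}\label{E:density}
\sum_{x\in Q}\rho_x\ge1\qquad\text{for every cube $Q\subset\Z^d$ of side $M$.}
\end{equation}
This allows any constant positive density, and it also allows deterministic configurations. Let $B(z,r)$ be the set of lattice sites within Euclidean distance $r$ of $z\in\R^d$. We show that the infection takes over a ball whose radius grows linearly.

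\begin{theorem}\label{T:main}
Let $d\ge2$ and $D_S,D_I,\lambda\in(0,\infty)$, and assume \eqref{E:density}. There is a constant $\gamma=\gamma(d,D_S,D_I,\lambda,M)>0$ such that almost surely, for all large $t$,
\[
S_t\cap B(0,\gamma t)=\emptyset,
\]
and every particle that started in $B(0,\gamma t)$ is infected at time $t$.
\end{theorem}

For independent walkers started from a Poisson process, linear growth is due to Kesten and Sidoravicius \cite{KS05} when the speeds agree, and to Dauvergne and Sly \cite{DS} in general. Under exclusion, Jara, Moreno and Ram\'irez \cite{JMR} treated a one-dimensional model with motionless susceptible particles. To our knowledge, the literature contains no linear lower bound under exclusion when both types move and $D_S\ne D_I$.

There are two obstacles. Since the speeds differ, the occupied sites do not evolve autonomously, and the reaction can deplete the region ahead of the front. Since the particles exclude one another, their paths do not form a Poisson process, and a particle of either type acquires a drift whenever the other type blocks it.

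The order of growth in Theorem \ref{T:main} is optimal. The set $\bigcup_{s\le t}I_s$ crosses each edge at rate at most $D_I+\lambda$. It is therefore dominated by first passage percolation with exponential weights, and it lies in $B(0,\gamma't)$ for some constant $\gamma'$ and all large $t$.

\begin{remark}
A common alternative rule transmits the infection when a particle tries to jump onto one of the other type. This is the case $\lambda=D_S+D_I$. The boundary case $D_I=0$, $\lambda=D_S$ is multi-particle diffusion limited aggregation (MDLA), for which Sidoravicius and Stauffer \cite{SS} proved linear growth with positive probability at densities close to $1$. By Theorem \ref{T:main}, giving the aggregated particles any positive mobility produces linear growth at every density.
\end{remark}

\subsection{Proof Sketch}

We fix a distant target and move a marker towards it through a sequence of attempts. An attempt at scale $L$ allows the infection time $L^2$ to advance a distance of order $L(\log L)^{1/3}$ beyond the marker. After a success we move the marker and halve the scale. After a failure we keep the marker and at least double the scale.

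An attempt is likely to succeed if there are of order $L^d$ susceptible particles just ahead of the marker. In that case polynomially many infections occur nearby, and an independent walker would cover the required distance with probability $L^{-o(1)}$. A supermartingale shows that our infected particles do essentially as well as independent ones. Exclusion among infected particles has a favourable sign. Blocking by a susceptible particle does not, but the blocker may be infected, and for slowly varying test functions this gain outweighs the loss.

It remains to show that few attempts are short of susceptible particles. Our rules force the past of the marker to recede faster than diffusively, whatever the outcomes were. So ahead of each attempt there is a funnel in space-time that the infection has never touched, and that is wide enough to contain a typical backward random walk. For a fixed family of funnels, lower deviations of the number of particles passing through them obey Poisson bounds. These are strong enough for a union bound over every possible history of the marker, so we never need the conditional law of the particles ahead of the front.

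Finally, the infection cannot approach the target this quickly unless new infections occur close to it. Varying the target shows that infections occur throughout a ball of linear radius, and the infected particles then catch all the others.

\subsection{Prior work}

Fronts of this reaction have long been studied in physics through simulations and approximate theories. See \cite{MSB}, the review \cite{Pa}, and \cite{KT} for the one-dimensional model with exclusion and two diffusion rates.

Most rigorous results concern independent walkers. Shape theorems are known when the susceptible particles are motionless \cite{AMP,RS} and when the speeds are equal \cite{KS08}. Gracar \cite{Gr} studies transmission at a finite rate, with recovery, among Poisson Brownian motions. For interacting particles, Baldasso and Teixeira \cite{BT} proved linear bounds for an infection carried by a one-dimensional zero-range process. Infections with recovery are studied on the zero-range process in \cite{BHO} and on the interchange process in \cite{HUVV}. In these three works the infection does not affect the motion. Gaudilli\`ere and Nardi \cite{GN} give upper bounds on the speed for a wide class of moving populations.

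We use three ideas from Dauvergne and Sly \cite{DS}. The first is to count only those susceptible particles whose past stays ahead of a superdiffusive front. The second, from their one-dimensional argument, is to raise the scale when the front is slow and lower it afterwards. The third is to spread the infection through a ball first and catch the remaining particles later. In dimensions $d\ge2$ they rely on independent Poisson processes attached to blocks and on a competition model from \cite{SS}. We use neither.

A union bound over space-time paths is also central to \cite{KS05}. The sign that drives both of our product supermartingales is the one behind Liggett's comparison inequality for symmetric exclusion \cite[Chapter VIII]{Li}; see \cite{GHM} for a version with time integrals.

\subsection{Future work}

We do not prove that the front has an asymptotic speed or shape. Our constant $\gamma$ also degenerates as $D_I\to0$, so the growth rate of MDLA at low density is not settled here.

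\subsection{Outline of the paper}

Section \ref{S:compare} develops the comparisons with independent walkers. Section \ref{S:linear} defines the attempts and proves Theorem \ref{T:main}. Two verifications are postponed: a comparison inequality for killed stirring paths (Section \ref{S:killed}) and the geometry of the funnels (Section \ref{S:geometry}).

\section{Comparison with independent walkers}\label{S:compare}

\subsection{Constructing the process}

Give each edge three independent Poisson clocks, independent of $S_0$.
\begin{itemize}
\item The {\bf $S$-clock} has rate $D_S$. When it rings, the endpoints exchange their contents unless one of them is infected.
\item The {\bf $I$-clock} has rate $D_I$. When it rings, the endpoints exchange their contents unless one of them is susceptible.
\item The {\bf transmission clock} has rate $\lambda$. When it rings on an edge with one particle of each type, the susceptible particle becomes infected.
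\end{itemize}
This standard graphical construction defines the process and the trajectory of each particle. The set $I_t$ is always finite and nonempty. Let $\cF_t$ be generated by $S_0$ and all clocks up to time $t$. Let $\cG_t$ be generated by $\cF_t$ and the $S$-clocks at \emph{all} times. Stopping times refer to $(\cF_t)$ and are finite.

A {\bf stirring path} crosses each incident edge whenever the $S$-clock of that edge rings, regardless of the configuration. It is a random walk with generator $D_S\Delta$, where $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. We write $w_x$ for the stirring path started from $x$ at time $0$.

A {\bf contact} is a pair of neighbours $(x,y)$ with $x$ infected and $y$ susceptible. A ring of its $S$-clock or its transmission clock is a {\bf collision} at $y$. In the second case it is an {\bf infection}, which we record as $(y,u)$ if it occurs at time $u$. Two facts will be used repeatedly.
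\begin{enumerate}[label=(F\arabic*)]
\item A susceptible particle follows its stirring path until its next collision.
\item Given the time and place of a collision and everything before it, the collision is an infection with probability $\lambda/(\lambda+D_S)$.
\end{enumerate}

Constants $c,C$ may change from line to line. Unless we say otherwise, they depend only on $d,D_S,D_I,\lambda,M$. By the \emph{drift} of a function of the process we mean the result of applying the generator and the time derivative. A nonnegative process with nonpositive drift is a supermartingale.

Let $X$ be a random walk with generator $D_S\Delta$ or $D_I\Delta$, and let $p_s$ be its transition kernel. We need the standard estimates
\begin{align}
\P\Big(\sup_{u\le s}|X_u-X_0|\ge r\Big)&\le Ce^{-cr/\sqrt{s+1}},\label{E:tail}\\
p_s(x,y)&\ge cs^{-d/2}e^{-C|x-y|^2/s}&&(s\ge1,\ |x-y|\le s),\label{E:lower}\\
\sup_{u\le s}p_u(x,y)&\le Cs^{-d/2}e^{-c|x-y|^2/s}&&(1\le\sqrt s\le|x-y|\le s).\label{E:upper}
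\end{align}

\subsection{Lower bounds on the spread}

Set $\theta=\min\{1,\lambda/(4D_I)\}$. For $z\in\R^d$ and $L\ge0$ define a smoothed indicator of $B(z,L)$ by
\[
\psi_{z,L}(x)=\big(1+e^{\theta(|x-z|-L)}\big)^{-1}.
\]

\begin{lemma}\label{L:super}
Let $T$ be a stopping time, and let $t\ge T$, $z$ and $L$ be $\cG_T$-measurable. Put $\phi_s=e^{(t-s)D_I\Delta}\psi_{z,L}$, and let $\mathcal J$ be the set of infections during $(T,t]$. Then
\[
\E\Big[\prod_{x\in I_t}\big(1-\psi_{z,L}(x)\big)\prod_{(y,u)\in\mathcal J}\big(1+\tfrac12\phi_u(y)\big)\,\Big|\,\cG_T\Big]\le\prod_{x\in I_T}\big(1-\phi_T(x)\big).
\]
\end{lemma}

\begin{proof}
Both $\psi_{z,L}$ and $1-\psi_{z,L}$ change by a factor of at most $e^\theta$ across an edge. Convolution preserves this property. Writing $\phi=\phi_s$, we get $\phi(y)-\phi(x)\le\theta\min\{\phi(y),1-\phi(x)\}$ for $x\sim y$. Hence
\begin{equation}\label{E:gentle}
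\frac{\phi(y)-\phi(x)}{1-\phi(x)}\le2\theta\phi(y).
\end{equation}
To see this, we may assume $\phi(y)>\phi(x)$. We then use the first term of the minimum if $\phi(x)\le1/2$, and the second term otherwise.

For $s\in[T,t]$ let
\[
H_s=\prod_{x\in I_s}(1-\phi_s(x))\prod_{(y,u)\in\mathcal J,\ u\le s}(1+\tfrac12\phi_u(y)).
\]
Rings of $S$-clocks do not change $H$. We compute its drift in the filtration $(\cG_s)$, divided by $H_s$. The time derivative contributes
\[
D_I\sum_{x\in I_s}\sum_{y\sim x}\frac{\phi(y)-\phi(x)}{1-\phi(x)}.
\]
The terms with $y$ vacant are cancelled exactly by the jumps of infected particles. If $x$ and $y$ are both infected, the terms $(x,y)$ and $(y,x)$ sum to
\[
-D_I\frac{(\phi(y)-\phi(x))^2}{(1-\phi(x))(1-\phi(y))}\le0.
\]
If $(x,y)$ is a contact, its term is at most $2D_I\theta\phi(y)\le\lambda\phi(y)/2$, by \eqref{E:gentle}. At rate $\lambda$ the transmission clock of this contact multiplies $H$ by $(1-\phi(y))(1+\phi(y)/2)\le1-\phi(y)/2$, which contributes at most $-\lambda\phi(y)/2$. So $H$ is a supermartingale.
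\end{proof}

\begin{corollary}\label{C:spread}
In the setting of Lemma \ref{L:super} the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $L$ is large enough, then for every $v\ge0$,
\[
\P\Big(I_t\cap B(z,2L)=\emptyset,\ \sum_{(y,u)\in\mathcal J}\phi_u(y)\ge v\,\Big|\,\cG_T\Big)\le2e^{-v/4}.
\]
\item If $I_T$ meets $B(z,r/8)$, then $\P(I_t\cap B(z,r)=\emptyset\mid\cG_T)\le Ce^{-cr/\sqrt{t-T+1}}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For large $L$ the sum of $\psi_{z,L}$ outside $B(z,2L)$ is at most $1/2$. The first product in Lemma \ref{L:super} is then at least $1/2$ whenever $I_t$ misses this ball. Part (i) follows from Markov's inequality and $1+\phi/2\ge e^{\phi/4}$.

For (ii) we may assume that $r$ is large. Take $L=r/2$ and $x\in I_T\cap B(z,L/4)$. The probability in question is at most
\[
2(1-\phi_T(x))\le2\P(|X_{t-T}-X_0|>L/4)+2e^{-\theta L/2},
\]
and \eqref{E:tail} applies.
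\end{proof}

Since Lemma \ref{L:super} holds conditionally on the $S$-clocks, we can aim at the future position of a susceptible particle.

\begin{lemma}\label{L:catch}
There is a constant $K\ge1$ such that the following holds for all large $\ell$. Suppose that at a stopping time $T$ a susceptible particle, chosen in an $\cF_T$-measurable way, is at a site $y$ with $\dist(y,I_T)\le\ell$. Given $\cF_T$, with probability at least $\ell^{-K}$ this particle is infected by time $T+K\ell^2$, at a site of $B(y,K\ell)$.
\end{lemma}

\begin{proof}
Let $w$ be the stirring path from $(y,T)$, let $t=T+\ell^2$, and let $z=w(t)$. By \eqref{E:tail}, there is a constant $C'$ such that with probability at least $1/2$ the path $w$ stays in $B(y,C'\ell)$ during $[T,t]$. This event and $z$ are $\cG_T$-measurable. On this event, Lemma \ref{L:super} with $L=0$ and \eqref{E:lower} give
\[
\E\Big[1-\prod_{x\in I_t}(1-\psi_{z,0}(x))\,\Big|\,\cG_T\Big]\ge c'\ell^{-d}.
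\]
For a large constant $C''$, the sum of $\psi_{z,0}$ outside $B(z,C''\log\ell)$ is at most $c'\ell^{-d}/2$. So $I_t$ meets this ball with conditional probability at least $c'\ell^{-d}/2$.

Suppose that both events occur and that the particle has had no collision during $(T,t]$. By (F1) it is at $z$. Condition on $\cF_t$, and take a lattice path $x_0,\dots,x_k=z$ with $x_0\in I_t$ and $k\le C\log\ell$. We ask for the following during the $j$th unit of time after $t$, for $1\le j\le k$.
\begin{itemize}
\item On the edge $\{x_{j-1},x_j\}$, the $I$-clock rings exactly once and the transmission clock rings at least once.
\item No other $I$-clock, and no $S$-clock, rings on an edge incident to $x_{j-1}$, $x_j$ or $z$.
\end{itemize}
These requirements have probability at least $c^k\ge\ell^{-C}$. If $x_{j-1}$ is infected at the start of the $j$th interval, they make $x_j$ infected at its end, whatever $x_j$ held before. Our particle cannot leave $z$ while it is susceptible, so it has a collision by time $t+k$.

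Thus, with probability at least $c\ell^{-C}$, the first collision of the particle after $T$ occurs in $B(y,C'\ell)$ by time $T+2\ell^2$. Now apply (F2).
\end{proof}

\subsection{Upper bounds on the motion}

Blocking can push a particle, but only at the risk of an infection. The next two lemmas quantify this for the two types.

\begin{lemma}\label{L:Sslow}
Let $s$ be large. The probability that a given particle is, at some time in $[0,s]$, susceptible and at distance at least $r$ from its starting point is at most $Ce^{-cr/\sqrt s}$.
\end{lemma}

\begin{proof}
Let $\beta=s^{-1/2}$, and let $W_t$ be one coordinate of the displacement, with either sign. Let $U_t$ equal $e^{\beta W_t}$ while the particle is susceptible, and $0$ afterwards. With no infected neighbours, the drift of $U$ is $2D_S(\cosh\beta-1)U\le2D_S\beta^2U$. Each infected neighbour changes it by at most $(D_S\beta-\lambda)U\le0$. Apply the maximal inequality to the supermartingale $e^{-2D_S\beta^2t}U_t$, and sum over coordinates and signs.
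\end{proof}

\begin{lemma}\label{L:Islow}
Let $r$ be large, $z\in\Z^d$, $m\ge0$ and $D=B(z,r^3/2)$. The following event has probability at most $e^{-cr}$: the set $I_m$ misses $D$, and there is $t\in[m,m+2r^4]$ such that $I_t$ meets $B(z,r)$ although no infection occurs in $D$ during $(m,t]$.
\end{lemma}

\begin{proof}
Let $f(x)=\exp(-\|x-z\|_1/r^2)$. Then $\Delta f\le2dr^{-4}f$, and $\delta:=\sum_{x\notin D}f(x)\le Cr^{2d}e^{-r/4}$. Let $Z_t$ equal $\sum_{x\in I_t}f(x)$ until the first infection in $D$ after time $m$, and $0$ from then on.

Before that infection, jumps contribute
\[
D_I\sum_{x\in I_t}\Delta f(x)+D_I\sum_{\text{contacts }(x,y)}(f(x)-f(y))
\]
to the drift of $Z$, because the terms from pairs of infected neighbours cancel. Consider a contact with $y\in D$. Its term in the second sum is at most $D_Ir^{-2}f(x)$, while its transmission clock contributes $-\lambda Z_t\le-\lambda f(x)$. The total is nonpositive. The contacts with $y\notin D$ together contribute at most $C\delta$, including transmissions. It follows that
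\[
e^{-2dD_Ir^{-4}(t-m)}Z_t+C\delta(m+2r^4-t)
\]
is a nonnegative supermartingale on $[m,m+2r^4]$. If $I_m$ misses $D$, it starts below $Cr^4\delta$. On the event in the lemma it reaches $e^{-4dD_I}/2$. The maximal inequality finishes the proof.
\end{proof}

\subsection{Funnels}

The supply of susceptible particles is controlled by the following inequality, which is proved in Section \ref{S:killed}.

\begin{lemma}\label{L:killed}
Let $(A_s)_{s\in[0,t]}$ be deterministic finite subsets of $\Z^d$ that change only finitely many times. Call a path $w$ \emph{alive} at time $s$ if $w(u)\in A_u$ for all $u\le s$. Given finitely many sets $B_j\subset\Z^d$ and times $s_j\in[0,t]$, let $N(w)$ be the number of $j$ such that $w$ is alive and in $B_j$ at time $s_j$. Then for every finite $U\subset\Z^d$,
\[
\E\exp\Big(-\sum_{x\in U}N(w_x)\Big)\le\prod_{x\in U}\E e^{-N(w_x)}.
\]
\end{lemma}

For $L\ge2$ set
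\[
h(L)=L(\log L)^{1/3}.
\]
Given $z\in\R^d$, a scale $L$ and an integer $m\ge0$, define the {\bf funnel}
\[
F(z,L,m)=\Big\{(y,s)\in\Z^d\times[0,m]:\ |y-z|\le\tfrac1{40}h\big(L\vee\sqrt{m-s}\big)\Big\}.
\]
Its {\bf outlet} is $B(z,L)\times\{m\}$, and its {\bf supply} is $|S_m\cap B(z,L)|$. It is {\bf clean} if $\dist(y,I_s)>1$ for all of its points $(y,s)$. A finite sequence of funnels $F(z_j,L_j,m_j)$ is {\bf separated} if the $m_j$ are nondecreasing and each funnel is disjoint from the outlets of all earlier ones.

\begin{proposition}\label{P:supply}
There is $c_0>0$ such that for every deterministic separated sequence of funnels with all $L_j$ large enough,
\[
\P\big(\text{for each $j$, funnel $j$ is clean and has supply less than $c_0L_j^d$}\big)\le\exp\Big(-c_0\sum_jL_j^d\Big).
\]
\end{proposition}

\begin{proof}
For a funnel $F(z,L,m)$, let $E$ be the set of paths that stay in it during $[0,m]$ and are in $B(z,L)$ at time $m$. We first show that for some $c_0>0$ and all large $L$,
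\begin{equation}\label{E:mean}
\sum_x\rho_x\P(w_x\in E)\ge4c_0L^d.
\end{equation}
For $m=0$ this is immediate from \eqref{E:density}. Let $m\ge1$. By \eqref{E:density}, every site $y$ satisfies
\[
\sum_x\rho_x\P\Big(w_x(1)=y,\ \sup_{s\le1}|w_x(s)-y|\le dM\Big)\ge c.
\]
Such a path belongs to $E$ if, during $[1,m]$, it stays in the funnel with halved radii and ends in $B(z,L)$. We sum over $y$ and reverse time. This bounds the left side of \eqref{E:mean} from below by
\[
c\sum_{y'\in B(z,L)}\P\Big(|w_{y'}(s)-z|\le\tfrac1{80}h(L\vee\sqrt s)\text{ for all }s\ge0\Big).
\]
Assume $L\le h(L)/160$, and apply \eqref{E:tail} with time $4^{k+1}L^2$ and distance $h(2^kL)/160$ for each $k\ge0$. Each probability above is then at least $1-C\sum_{k\ge0}\exp(-c(\log(2^kL))^{1/3})$. This exceeds $1/2$ for large $L$, which proves \eqref{E:mean}.

Now apply Lemma \ref{L:killed}, taking for $A_s$ the time-$s$ section of the union of the funnels, and for $B_j\times\{s_j\}$ the outlets. Let $E_j$ be the set of paths associated with funnel $j$. These sets are disjoint by separation, and $N\ge1$ on their union. Let $\mathcal N=\sum_{x\in S_0}N(w_x)$. Averaging over $S_0$ gives
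\[
\E e^{-\mathcal N}\le\exp\Big(-(1-e^{-1})\sum_x\rho_x\P(N(w_x)\ge1)\Big)\le\exp\Big(-2c_0\sum_jL_j^d\Big).
\]
If all the funnels are clean, then by (F1) every alive path started in $S_0$ still carries its susceptible particle. In that case $\mathcal N$ is at most the total supply. Markov's inequality completes the proof.
\end{proof}

\section{Linear growth in dimension $d\ge2$}\label{S:linear}

\subsection{A sequence of attempts}

Fix $\ep\in(0,1/4]$ and a large integer $L_0$. Let $n$ be large in terms of these, and fix a target $z\in B(0,n)$. We measure progress from $x$ to $y$ by
\[
g_x(y)=|x-z|-|y-z|-\tfrac12|y-x|,\qquad x,y\in\R^d.
\]
The last term charges for sideways movement, and it will limit the number of possible histories. The function $g_x$ is $\frac32$-Lipschitz, and
\begin{equation}\label{E:triangle}
g_x(y)\ge g_x(x')+g_{x'}(y).
\end{equation}

\begin{definition}
We define markers $x_i$, stopping times $T_i$ and scales $L_i$, starting from $x_0=0$, $T_0=0$ and $L_0$. Write $h_i=h(L_i)$ and $m_i=\lceil T_i\rceil$. If $|x_i-z|<3h_i$ or $L_i>n^{\ep/2}$, we stop and set $\nu=i$. Otherwise we run {\bf attempt} $i$.
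\begin{enumerate}[label=(\alph*)]
\item The attempt {\bf succeeds} if at some time in $[T_i,m_i+L_i^2]$ an infected site $y$ has $g_{x_i}(y)\ge h_i$. Then $T_{i+1}$ is the first such time, $x_{i+1}$ is such a site at that time, chosen by a fixed rule, and $L_{i+1}=\max\{L_i/2,L_0\}$.
\item Otherwise it {\bf fails}. Then $T_{i+1}=m_i+L_i^2$ and $x_{i+1}=x_i$. We set $L_{i+1}=2^jL_i$, where $j\ge1$ is the least integer such that $I_{T_{i+1}}$ meets $B(x_i,h(2^jL_i))$.
\end{enumerate}
\end{definition}

By construction,
\begin{equation}\label{E:near}
\dist(x_i,I_{T_i})\le h_i\qquad\text{for all }i\le\nu.
\end{equation}
A success reduces $|x_i-z|$ by at least $h_i+\frac12|x_{i+1}-x_i|$, and we may assume $h_0\ge12$. A success lowers $\log_2L_i$ by at most one, and a failure raises it by at least one. Therefore
\begin{equation}\label{E:count}
\sum_{i<\nu}|x_{i+1}-x_i|\le2n,\qquad\nu-j\le\tfrac16|x_j-z|+\log_2n+1\quad(0\le j\le\nu).
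\end{equation}
In particular $\nu\le n$.

For $i<\nu$, let $z_i$ be the point at distance $2.2h_i$ from $x_i$ on the segment from $x_i$ to $z$. Then $g_{x_i}(z_i)=1.1h_i$. We take $L_0$ large enough that $h(L)>30L$ for $L\ge L_0$, so that $g_{x_i}\ge h_i$ on $B(z_i,2L_i)$. The funnel of attempt $i$ is $F_i=F(z_i,L_i,m_i)$. We call the attempt {\bf starved} if $T_{i+1}>m_i$ and the supply of $F_i$ is less than $c_0L_i^d$.

The next proposition is deterministic. We prove it in Section \ref{S:geometry}.

\begin{proposition}\label{P:geometry}
If $i<\nu$ and $T_{i+1}>m_i$, then $F_i$ is clean, and it is disjoint from the outlet of $F_j$ for every $j<i$.
\end{proposition}

\subsection{Starved attempts}

\begin{lemma}\label{L:starved}
There is a constant $C_1$, not depending on $L_0$, such that for large $n$ the following hold with probability at least $1-e^{-c\log^2n}$.
\begin{enumerate}[label=(\roman*)]
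\item Every starved attempt has $L_i\le\log n$.
\item $\displaystyle\sum_{i\text{ starved}}L_i^d\le C_1\Big(n+\sum_{i<\nu}\log L_i\Big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The funnel $F_i$ is determined by $x_i\in B(z,n)$, $L_i\le n$ and $m_i\le n^2$, so there are polynomially many possibilities for it. Apply Proposition \ref{P:supply} separately to each of those with scale above $\log n$. Since $d\ge2$, this and Proposition \ref{P:geometry} give (i).

For (ii), define the \emph{history} to be $\nu$, the sequence $(x_i,L_i,m_i)_{i<\nu}$, and the set $J$ of starved attempts. On the event that a given history occurs, the funnels indexed by $J$ are clean and separated, by Proposition \ref{P:geometry}. These funnels are determined by the history. By Proposition \ref{P:supply}, the history therefore has probability at most $\exp(-c_0\sum_{i\in J}L_i^d)$.

By \eqref{E:count}, the marker makes at most $n$ steps, of total length at most $2n$. So there are at most $e^{C'n}$ choices for $\nu$, the markers and $J$, where $C'$ depends only on $d$. Also $m_{i+1}-m_i\in\{0,\dots,L_i^2\}$, and $\sum_L(L^2+1)L^{-4}\le1$ when $L$ runs over the possible scales. Hence
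\[
\sum_{\text{histories}}\ \prod_{i<\nu}L_i^{-4}\le e^{C'n}.
\]
The histories with $c_0\sum_{i\in J}L_i^d\ge(C'+1)n+4\sum_{i<\nu}\log L_i$ thus have total probability at most $e^{-n}$.
\end{proof}

Attempts that are not starved rarely fail. This is the content of the next proposition.

\begin{proposition}\label{P:step}
There is a function $\delta(L)$, tending to $0$ as $L\to\infty$, with the following property. Let $T$ be a stopping time and $m=\lceil T\rceil$. Let $v\in\R^d$ and $L$ be $\cF_T$-measurable, with $\dist(v,I_T)\le4h(L)$. Then
\[
\P\big(|S_m\cap B(v,L)|\ge c_0L^d,\ I_{m+L^2}\cap B(v,2L)=\emptyset\mid\cF_T\big)\le\delta(L).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{P:step}}

All probabilities are conditional on $\cF_T$, and every $o(1)$ is uniform as $L\to\infty$. With $K$ as in Lemma \ref{L:catch}, set
\[
R=L(\log L)^{2/5},\qquad\ell=L^{1/(K+2)},\qquad k=\Big\lfloor\frac{L^2}{4K\ell^2}\Big\rfloor,\qquad t_j=m+\frac{L^2}4+jK\ell^2.
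\]
Then $h(L)=o(R)$, $e^{R^2/L^2}=L^{o(1)}$ and $t_k\le m+L^2/2$.

{\bf Step 1: The infection stays nearby.} By Corollary \ref{C:spread}(ii), for each $j<k$ the set $I_{t_j}$ misses $B(v,2R)$ with probability at most $Ce^{-cR/L}=o(1)$. By Markov's inequality, with probability $1-o(1)$ it meets this ball for at least $k/2$ indices $j<k$.

{\bf Step 2: The supply spreads out.} Let $D=B(v,AR)$, where $A$ is a large constant. Take $x\in B(v,L)$, $y\in B(v,3R)$ and $s\in[L^2/4,L^2/2]$. By the strong Markov property, a stirring path goes from $x$ to $y$ in time $s$ without leaving $D$ with probability at least
\[
p_s(x,y)-\max_{y'}\sup_{u\le s}p_u(y',y),
\]
where $y'$ runs over the sites outside $D$ that are adjacent to $D$. By \eqref{E:lower} and \eqref{E:upper}, we can fix $A$ so that this is at least $L^{-d-o(1)}$.

Condition on $\cF_m$, and suppose that $|S_m\cap B(v,L)|\ge c_0L^d$. Start stirring paths from these sites at time $m$, and kill them when they leave $D$. For $y\in B(v,2R)$ and $j<k$, the expected number of alive paths in $B(y,\ell)$ at time $t_j$ is at least $\ell^dL^{-o(1)}\ge\ell$. By Lemma \ref{L:killed}, the number is less than $\ell/2$ with probability at most
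\[
\exp\big(\ell/2-(1-e^{-1})\ell\big)\le e^{-\ell/10}.
\]
So with probability $1-o(1)$ it is at least $\ell/2$ for all such $y$ and $j$.

{\bf Step 3: Many infections occur.} Call $j<k$ \emph{ready} if at time $t_j$ some susceptible particle is within distance $\ell$ of an infected site in $B(v,2R)$. By (F1), each alive path still carries its susceptible particle unless that particle has had a collision in $D$. On the events of Steps 1 and 2, one of the following therefore holds.
\begin{enumerate}[label=(\alph*)]
\item At least $\ell/2$ collisions occur in $D$ during $(m,t_k]$.
\item At least $k/2$ indices are ready.
\end{enumerate}
By (F2), each successive collision in $D$ is an infection with conditional probability $\lambda/(\lambda+D_S)$. By Lemma \ref{L:catch}, each ready index $j$ produces an infection in $D$ during $(t_j,t_{j+1}]$ with probability at least $\ell^{-K}$ given $\cF_{t_j}$. Moreover $k\ell^{-K}\ge cL$. We compare with a binomial variable in each case. For a small constant $c'>0$, the probability that (a) or (b) holds while fewer than $c'\ell$ infections occur in $D\times(m,t_k]$ is $o(1)$.

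{\bf Step 4: The infection arrives.} Apply Corollary \ref{C:spread}(i) with the function $\psi_{v,L}$ and final time $m+L^2$. By \eqref{E:lower}, every $(y,u)\in D\times(m,t_k]$ has $\phi_u(y)\ge L^{-o(1)}$. The probability that $c'\ell$ infections occur there and that $I_{m+L^2}$ still misses $B(v,2L)$ is thus at most $2\exp(-\ell L^{-o(1)})=o(1)$. Adding the errors from the four steps proves the proposition. \qed

\subsection{Linear growth}

We can now show that the infection comes close to the target in linear time. We also record that its final approach is fast. Constants in this subsection may depend on $\ep$ and $q$.

\begin{theorem}\label{T:reach}
For every $\ep\in(0,1/4]$ and $q>0$ there is an integer $A$ such that the following holds for all large $n$ and all $z\in B(0,n)$. With probability at least $1-n^{-q}$, there is a time $\sigma\le An$ with
\[
\dist(z,I_\sigma)\le n^\ep\qquad\text{and}\qquad\dist(z,I_t)\ge n^{-\ep}(\sigma-t)-n^\ep\quad\text{for all }t\le\sigma.
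\]
\end{theorem}

\begin{proof}
We take $\sigma=T_\nu$. Fix $p>(q+1)/\ep$, and let $V_i=(L_i/L_0)^2$. For a constant $\Lambda$ and $i<\nu$, define
\[
Y_i=\frac{V_{i+1}}{V_i}\one\{V_{i+1}>\Lambda V_i\}+\Lambda\one\{\text{attempt $i$ fails and is not starved}\}.
\]
For $i\ge\nu$ put $Y_i=0$ and $T_i=T_\nu$. By \eqref{E:near} and Corollary \ref{C:spread}(ii),
\[
\P(V_{i+1}>4^jV_i\mid\cF_{T_i})\le Ce^{-c2^j}\qquad(j\ge3,\ i<\nu),
\]
with constants that do not depend on $L_0$. We can therefore choose $\Lambda$, independently of $L_0$, so that the first term of $Y_i$ has conditional $L^p$ norm at most $1/8$. By \eqref{E:near} we have $\dist(z_i,I_{T_i})\le4h_i$. Proposition \ref{P:step} then gives the same bound for the second term once $L_0$ is large. Fix such an $L_0$ with $L_0\ge4\Lambda C_1$. We now have $\E[Y_i^p\mid\cF_{T_i}]\le4^{-p}$ and, for $i<\nu$,
\begin{equation}\label{E:recursion}
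V_{i+1}\le(\tfrac14+Y_i)V_i+1+\Lambda V_i\one\{i\text{ starved}\}.
\end{equation}
Let $\Omega$ be the event of Lemma \ref{L:starved}.

We first bound the largest scale. Define $U_0=1$ and $U_{i+1}=(\frac14+Y_i)U_i+1+\Lambda\log^2n$. On $\Omega$ we have $V_i\le U_i$ for $i\le\nu$. Since $\|U_{i+1}\|_p\le\frac12\|U_i\|_p+C\log^2n$, we get $\|U_i\|_p\le C\log^2n$ for all $i$. By Markov's inequality and a union bound over $i\le n$, we conclude that $L_\nu\le n^{\ep/2}$ with probability $1-o(n^{-q})$. In that case the procedure stopped because $|x_\nu-z|<3h_\nu$, and \eqref{E:near} gives $\dist(z,I_\sigma)\le4h_\nu\le n^\ep$.

Next we bound $\Sigma=\sum_{i<\nu}V_i$. The sum
\[
Z=\sum_{i<\nu}V_i\big(Y_i-\E[Y_i\mid\cF_{T_i}]\big)
\]
consists of at most $n$ martingale differences, each of $L^p$ norm at most $n^\ep$. Burkholder's inequality gives $\|Z\|_p\le Cn^{3/4}$, so $Z\le n$ with probability $1-o(n^{-q})$. Since $d\ge2$ and $\log L_i\le L_0V_i$, on $\Omega$ we have
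\[
\Lambda\sum_{i\text{ starved}}V_i\le\frac{\Lambda C_1}{L_0^2}\big(n+L_0\Sigma\big)\le n+\frac\Sigma4.
\]
Summing \eqref{E:recursion} on $\Omega\cap\{Z\le n\}$ yields $\Sigma\le1+3n+\frac34\Sigma$. Hence $\sigma\le m_\nu\le L_0^2\Sigma\le16L_0^2n$.

Finally, let $t\in[T_j,T_{j+1})$ with $j<\nu$, and let $y\in I_t$. Then
\[
h_j>g_{x_j}(y)\ge g_{x_j}(z)-\tfrac32|y-z|=\tfrac12|x_j-z|-\tfrac32|y-z|.
\]
No attempt lasts longer than $2n^\ep$, so $\nu-j\ge(\sigma-t)/(2n^\ep)$. With \eqref{E:count} this gives
\[
|y-z|\ge\tfrac13|x_j-z|-h_j\ge n^{-\ep}(\sigma-t)-2\log_2n-2-h(n^{\ep/2}).
\]
For large $n$ this is the second assertion.
\end{proof}

\subsection{Infection behind the front}

\begin{proposition}\label{P:dense}
For every $\eta\in(0,1/4)$ there is an integer $A$ such that the following holds for all large $n$, with probability at least $1-n^{-2}$. For every $z\in B(0,n/2)$ and every integer $t\in[2An,3An]$,
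\[
\dist(z,I_t)\le2n^{2\eta}.
\]
\end{proposition}

\begin{proof}
Take $A$ from Theorem \ref{T:reach} with $\ep=\eta/3$ and $q=d+3$, and let $r=n^\ep$. Constants below may depend on $\eta$. Let $\mathcal E$ be the event that for every site $y$ with $n^\eta\le|y|\le n$, an infection occurs in $B(y,n^\eta/2)$ by time $An$.

Fix such a site $y$, and suppose that the conclusion of Theorem \ref{T:reach} holds with target $y$. Let $m=\max\{0,\lfloor\sigma-r^4\rfloor\}$, so that $\sigma\in[m,m+2r^4]$. If $\sigma\ge r^4$, then $\dist(y,I_m)\ge r^3-r$. Otherwise $m=0$ and $\dist(y,I_m)=|y|\ge r^3$. In both cases $I_m$ misses $B(y,r^3/2)$, while $I_\sigma$ meets $B(y,r)$. By Lemma \ref{L:Islow} and a union bound over $m\le An$ and over $y$, we get $\P(\mathcal E^c)\le Cn^{-3}$.

Now fix $z$ and $t$ as in the statement. The ball $B(z,\sqrt n)$ contains at least $cn^{d/2-\eta d}$ sites $y$ of the above kind whose mutual distances exceed $n^\eta$. On $\mathcal E$, at least this many infections occur in $B(z,2\sqrt n)$ by time $An$. Apply Corollary \ref{C:spread}(i) with $T=0$ and $L=n^{2\eta}$. By \eqref{E:lower}, the value of $\phi$ at each of these infections is at least $cn^{2\eta d-d/2}$. Therefore
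\[
\P\big(\mathcal E,\ \dist(z,I_t)>2n^{2\eta}\big)\le2\exp(-cn^{\eta d}).
\]
A union bound over $z$ and $t$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Let $\eta=1/(4K+8)$, take $A$ from Proposition \ref{P:dense}, and put $\ell=2n^{2\eta}$. Then $\ell^{K+2}\le C\sqrt n$.

Apply Lemma \ref{L:Sslow} and sum over starting sites. With probability at least $1-e^{-c\sqrt n}$, for every $x\in S_0$ the particle from $x$ stays within distance $\max\{n,|x|\}/8$ of $x$ for as long as it is susceptible, up to time $4An$. Call this event $\mathcal A$.

Consider a particle that starts in $B(0,n/2)$. Test it at the times $2An+j\lceil K\ell^2\rceil$, $j\ge0$, that are at most $3An-K\ell^2$. There are at least $cn/\ell^2$ of these. Suppose that at one of them the particle is susceptible and within distance $\ell$ of an infected site. By Lemma \ref{L:catch}, it is infected within a further time $K\ell^2$ with conditional probability at least $\ell^{-K}$. So the probability that it is in this position at every test and is still susceptible at time $3An$ is at most
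\[
(1-\ell^{-K})^{cn/\ell^2}\le e^{-c\sqrt n}.
\]
We take a union bound over these particles and use Proposition \ref{P:dense}. With probability at least $1-2n^{-2}$, the event $\mathcal A$ holds and no particle remains susceptible and inside $B(0,n/2)$ throughout $[0,3An]$.

Assume that this happens, and let $t\in[3An,4An]$. Suppose a particle is susceptible at time $t$, and that it either lies in $B(0,n/4)$ at that time or started in $B(0,n/4)$. By $\mathcal A$, it started in $B(0,3n/8)$ and has stayed in $B(0,n/2)$. This is a contradiction.

By the Borel--Cantelli lemma, the conclusion holds almost surely for all large $n$. Every large $t$ lies in some interval $[3An,4An]$, and then $n/4\ge t/(16A)$. The theorem follows with $\gamma=1/(16A)$. \qed

\section{Proof of Lemma \ref{L:killed}}\label{S:killed}

Call a time \emph{special} if it is one of the $s_j$ or if the sets $A_s$ change there. Almost surely no clock rings at a special time. For a time $s$ that is not special, start a single stirring path from $x$ at time $s$, and kill it as soon as it is outside the current set. Let $u_s(x)$ be the expectation of $e^{-N'}$, where $N'$ counts the $j$ with $s_j>s$ for which this path is alive and in $B_j$ at time $s_j$. Then $u_s>0$, and $u_s=1$ outside $A_s$. Between special times, $\partial_su_s+D_S\Delta u_s=0$ on $A_s$.

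Let $\zeta_s$ be the set of positions of the alive paths among $(w_x)_{x\in U}$, and let $N_s$ be their total count up to time $s$. Define
\[
H_s=e^{-N_s}\prod_{x\in\zeta_s}u_s(x).
\]
Across a special time, the changes in $N_s$ and $\zeta_s$ are offset exactly by the change in $u_s$. Between special times, a ring on an edge with exactly one endpoint in $\zeta_s$ moves that path, and its contribution to the drift cancels the corresponding term of the time derivative. This includes jumps out of $A_s$, because $u_s=1$ there. A ring on an edge with both endpoints in $\zeta_s$ leaves $H$ unchanged. The drift is therefore
\[
-D_SH_s\sum_{\{x,y\}\subset\zeta_s,\ x\sim y}\Big(\frac{u_s(y)}{u_s(x)}+\frac{u_s(x)}{u_s(y)}-2\Big)\le0.
\]
So $H$ is a bounded supermartingale. Its limit as $s\downarrow0$ is the right side of the claimed inequality, and its limit as $s\uparrow t$ is the random variable on the left side. The case $t=0$ is trivial. \qed

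\section{Proof of Proposition \ref{P:geometry}}\label{S:geometry}

We use that $2h(L)\le h(2L)\le3h(L)$, and that $h(L)/L^2$ is decreasing for $L\ge2$. For $j\le i$ let $H_j=\sum_{k=j}^ih_k$.

We first bound the width of the funnel. Let $(y,s)\in F_i$ with $s\ge T_j$. Then $m_i-s\le1+m_i-m_j\le\sum_{k=j}^iL_k^2$. Since $h$ is increasing and $h(L)/L^2$ is decreasing,
\begin{equation}\label{E:width}
|y-z_i|\le\frac1{40}\,h\Big(\Big(\sum_{k=j}^iL_k^2\Big)^{1/2}\Big)\le\frac{H_j}{40}.
\end{equation}

Next we show that
\begin{equation}\label{E:margin}
g_{x_j}(z_i)\ge1.1h_j+0.09H_j\qquad\text{for }j<i.
\end{equation}
Let $W$ be $h_i$ plus the sum of $h_k$ over the successful attempts $k$ with $j<k<i$. A failure at least doubles $h_k$. So the sum of $h_k$ over a run of failures is at most the value of $h$ at the attempt that follows the run. It follows that $h_{j+1}\le W$ and $H_{j+1}\le2W$. Iterating \eqref{E:triangle} gives
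\[
g_{x_j}(z_i)\ge\sum_{k=j}^{i-1}g_{x_k}(x_{k+1})+g_{x_i}(z_i)\ge h_j\one\{j\text{ succeeds}\}+W.
\]

{\bf Case 1: Attempt $j$ succeeds.} Then $h_j\le3h_{j+1}\le3W$, and so $g_{x_j}(z_i)\ge1.1h_j+0.7W$.

{\bf Case 2: Attempt $j$ fails.} Then $h_j\le h_{j+1}/2\le W/2$, and so $g_{x_j}(z_i)\ge1.1h_j+0.45W$.

In both cases $H_j=h_j+H_{j+1}\le5W$, and \eqref{E:margin} follows.

Now combine \eqref{E:width} with \eqref{E:margin}, the identity $g_{x_i}(z_i)=1.1h_i$ and the Lipschitz bound on $g$. For $(y,s)\in F_i$ with $s\ge T_j$, we obtain
\begin{equation}\label{E:final}
g_{x_j}(y)\ge1.15h_j\quad\text{if }j<i,\qquad g_{x_j}(y)\ge1.05h_j\quad\text{if }j=i.
\end{equation}

Let $(y,s)\in F_i$. Since $s\le m_i<T_{i+1}$, there is $j\le i$ with $s\in[T_j,T_{j+1})$. By the definition of $T_{j+1}$, every site of $I_s$ has $g_{x_j}<h_j$. By \eqref{E:final}, every site within distance $1$ of $y$ has $g_{x_j}\ge1.05h_j-\frac32\ge h_j$. Hence $F_i$ is clean.

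Finally let $j<i$. Every site $y\in B(z_j,L_j)$ has $g_{x_j}(y)\le1.1h_j+\frac32L_j<1.15h_j$, because $h_j>30L_j$. Since $m_j\ge T_j$, \eqref{E:final} shows that $(y,m_j)\notin F_i$. So $F_i$ is disjoint from the outlet of $F_j$. \qed

\end{document}
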